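\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\Hp}{\mathbf{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newtheorem{ethm}{Theorem}[section]
\newtheorem{ecor}[ethm]{Corollary}
\newtheorem{eprop}[ethm]{Proposition}
\newtheorem{elem}[ethm]{Lemma}
\theoremstyle{definition}
\newtheorem{edefi}[ethm]{Definition}
\theoremstyle{remark}
\newtheorem{erem}[ethm]{Remark}

\begin{document}
\title{Counting the extremals of a Sobolev inequality,\\ and optimal constants on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the extremals of a Sobolev inequality with exponent $2n/(n-2)$ depend on at most $n+1$ parameters, and that only the geometry of the round sphere reaches this number. No curvature assumption is made, $n$ need not be an integer, and the underlying spectral bound holds for every Dirichlet form. Hence an extremal breaks at most $n+1$ continuous symmetries, which yields symmetry theorems without rearrangement or moving planes. We deduce the optimal Sobolev inequality on the real, complex, quaternionic and octonionic projective spaces. We also prove that on every symmetric space of noncompact type and dimension $n\ge3$, except the real hyperbolic spaces with $n\ge4$, the whole spectral gap can be subtracted from Sobolev's inequality while keeping the Euclidean constant. Further applications concern Yamabe metrics, Carnot groups and the Felli-Schneider criterion.
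\end{abstract}

\section{Introduction and main results}

\subsection{Sobolev's inequality and its extremals}
Let $M$ be a connected manifold with a smooth positive measure $\mu$, let $\Gamma$ be the carr\'e du champ of a Riemannian or sub-Riemannian metric, and let $S$ be a smooth function. Fix a real number $n>2$ and set $p=\frac{2n}{n-2}$. We consider inequalities of the form
\begin{equation}\label{sob}
\|u\|_p^2\le C\,\B(u),\qquad \B(u)=\int\big(\Gamma(u)+Su^2\big)d\mu,\qquad u\in\mathcal C_c^\infty(M),
\end{equation}
where $C$ is the optimal constant. They extend to the completion $\mathcal H\subset L^p(\mu)$ of $\mathcal C_c^\infty(M)$ for $\B$. An \emph{extremal} is a smooth positive $u\in\mathcal H$ with $\|u\|_p=1$ and $C\B(u)=1$. By the usual regularity theory and the strong maximum principle, every case of equality is a multiple of an extremal. On $\R^n$ with $S=0$, the optimal constant is
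$$
C_n=\frac4{n(n-2)}|\Sp^n|^{-2/n}.
$$

The Caffarelli-Kohn-Nirenberg (CKN) inequalities are of this type. Their extremals are not radial when the radial solution is linearly unstable \cite{FS}, and Dolbeault, Esteban and Loss \cite{DEL} proved that they are radial otherwise. Dupaigne, Gentil and Zugmeyer \cite{DGZ} explained this through a conformal change to a weighted manifold of finite measure, the CKN sphere. It satisfies an integrated curvature-dimension condition, and its Sobolev extremals are powers of Poincar\'e extremals.

That argument, like rearrangement and moving planes, relies on special geometry. Two questions arise. How much symmetry can an extremal of \eqref{sob} lose in general? And can $C$ be computed on spaces where neither the curvature nor the spectral gap gives its value? We answer the first with a sharp universal bound, and use it to answer the second on symmetric spaces.

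\subsection{Conformal invariance and the number of extremals}
Let $(E,\mu)$ be a probability space and $\E$ a Dirichlet form on $L^2(\mu)$, with domain $\mathcal D\ni1$, $\E(1)=0$, and generator $L$. Consider the tight Sobolev inequality, normalized as on $\Sp^n$:
\begin{equation}\label{tight}
\|f\|_p^2\le\|f\|_2^2+\frac4{n(n-2)}\E(f),\qquad f\in\mathcal D.
\end{equation}
It implies Poincar\'e's inequality $n\,\mathrm{Var}_\mu(f)\le\E(f)$, whose extremals of mean zero form the space $\ker(L+n)$.

\begin{ethm}[Multiplicity bound]\label{mult}
Assume \eqref{tight}. Then
$$
\dim\ker(L+n)\le n+1 .
$$
More generally, there is $\eta_n>0$, depending only on $n$, such that $-L$ has at most $n+1$ eigenvalues in $(0,n+\eta_n)$, counted with multiplicity. If $\dim\ker(L+n)=n+1$, this space has a basis $(\varphi_i)$ such that
\begin{equation}\label{rigid}
\sum_i\varphi_i^2=1,\qquad L(\varphi_i\varphi_j)=2\delta_{ij}-2(n+1)\varphi_i\varphi_j .
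\end{equation}
\end{ethm}

To apply this to \eqref{sob}, we move within the $n$-conformal class of $(M,\mu,\Gamma)$, in the sense of \cite[Sec.~6.9]{BGL} and \cite{DGZ}.

\begin{edefi}[The triple of an extremal]
Given an extremal $u$ of \eqref{sob}, let
$$
\mu_u=u^p\mu,\qquad \Gamma_u=\frac{n(n-2)}4\,C\,u^{2-p}\,\Gamma .
$$
Let $L_u$ be the generator of the closure $\E_u$ of the form $\int\Gamma_u(f)d\mu_u$, $f\in\mathcal C^\infty_c(M)$. The \emph{nullity} of $u$ is $N(u)=\dim\ker(L_u+n)$. It is the dimension of the kernel of the linearized Euler-Lagrange equation.
\end{edefi}

\begin{ethm}[Number and symmetry of the extremals]\label{main}
Let $u$ be an extremal of \eqref{sob}.
\begin{enumerate}
\item[(i)] $N(u)\le n+1$. If equality holds, then $\dim M=n$, $\Gamma$ is Riemannian, and there is a local isometry from $(M,\Gamma_u)$ to $\Sp^n$.
\item[(ii)] Some $L^p$-neighbourhood of $u$ in the set of extremals injects continuously into $\R^{N(u)}$.
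\item[(iii)] If a Lie group $G$ acts continuously on $L^p(\mu)$ and preserves the set of extremals, then the stabilizer $G_u$ satisfies $\dim G-\dim G_u\le N(u)$.
\end{enumerate}
\end{ethm}

\begin{ecor}[Yamabe metrics]\label{yam}
Let $g$ be a Yamabe minimizer with positive scalar curvature $sc_g$ on a closed connected manifold of dimension $n\ge3$, not conformal to the round sphere. Then $\ker(\Delta_g+\frac{sc_g}{n-1})$ has dimension at most $n$, and the isometry group of $g$ has codimension at most $n$ in its conformal group.
\end{ecor}

\begin{erem}
\begin{itemize}
\item On the Felli-Schneider curve, the CKN sphere of topological dimension $d\le n$ has nullity $d+1$, see \cite{DGZ}. So the value $\lfloor n\rfloor+1$ is attained, also by spaces where $CD(n-1,n)$ fails.
\item Under $Ric\ge n-1$, the multiplicity bound is a classical consequence of Obata's equation \cite{Ob}. Bakry and Ledoux \cite{BL} discovered that \eqref{tight} alone implies Myers' diameter bound; see also \cite{ALLSW} for Yamabe metrics. Theorem~\ref{mult} is a spectral statement of the same nature.
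\item Higher order expansions along a degenerate direction were used by Rothaus \cite{Ro} for logarithmic Sobolev inequalities, and in \cite{Fr,FP} for explicit models. Our observation is that one suitable expansion bounds the fourth moment of \emph{every} Poincar\'e extremal on \emph{every} space. The classical averaging behind Sidelnikov's inequality then turns this into a bound on the dimension.
\end{itemize}
\end{erem}

\subsection{The projective spaces}
On a closed $n$-manifold of volume $V$, an inequality $\|u\|_p^2\le A\|\nabla u\|_2^2+B\|u\|_2^2$ forces $A\ge C_n$ and $B\ge V^{-2/n}$. Finding the best $B$ when $A=C_n$, and the best $A$ when $B=V^{-2/n}$, are basic problems of the $AB$ program \cite{He,DH}. Both are solved on the round sphere. On the projective spaces, to our knowledge, only non-matching bounds were available: those of Hebey and Vaugon for $B$ in the real case (see \cite{He}), and those given for $A$ by curvature arguments.

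\begin{ethm}[Sobolev inequality for the projective spaces]\label{proj}
Let $X=\mathbf KP^\ell$, $\ell\ge2$, be a real, complex, quaternionic or octonionic projective space with its symmetric metric, of real dimension $n\ge3$ and volume $V$. Then, for all $u\in H^1(X)$,
\begin{equation}\label{eqproj}
\|u\|_p^2\le C_n\|\nabla u\|_2^2+V^{-2/n}\|u\|_2^2 .
\end{equation}
Neither constant can be lowered, whatever the value of the other. Equality holds only for constant functions.
\end{ethm}

\begin{erem}
\begin{itemize}
\item On $\mathbf CP^2$, with $Ric=6$ and normalized volume $\mu$, \eqref{eqproj} reads
$$\Big(\int u^4d\mu\Big)^{1/2}\le\frac{\sqrt3}8\int|\nabla u|^2d\mu+\int u^2d\mu.$$
The curvature-dimension condition gives the upper bound $\frac14$ for this constant, and the spectral gap gives the lower bound $\frac16$.
\item The real case says that, for even functions on $\Sp^n$, the optimal constant in \eqref{tight} is exactly $2^{-2/n}\frac4{n(n-2)}$.
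\item The proof uses no isoperimetric information. Isoperimetric regions need not be balls here, see \cite{Vi}.
\end{itemize}
\end{erem}

\subsection{The hyperbolic spaces and their analogues of higher rank}
Let $\lambda_0$ denote the bottom of the spectrum of $-\Delta$. On $\Hp^n$, conformal invariance allows one to subtract $\frac{n(n-2)}4\|u\|_2^2$ from the Dirichlet integral and keep the constant $C_n$. For $n\ge4$ one cannot subtract more, see \cite{He}. For $n=3$, Benguria, Frank and Loss \cite{BFL} proved that one can subtract $\lambda_0\|u\|_2^2$. Among symmetric spaces, the behaviour of $\Hp^3$ turns out to be the rule.

\begin{ethm}[Poincar\'e-Sobolev inequality]\label{hyp}
Let $X$ be a simply connected symmetric space of nonpositive curvature and dimension $n\ge3$. The inequality
\begin{equation}\label{eqhyp}
\|u\|_p^2\le C_n\big(\|\nabla u\|_2^2-\lambda_0\|u\|_2^2\big),\qquad u\in H^1(X),
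\end{equation}
holds if and only if $X$ is not a real hyperbolic space of dimension $n\ge4$.
\end{ethm}

Again, neither constant can be improved. In rank one the proof rests on Theorem~\ref{main}. In higher rank it is independent of it, and goes through a reduction to the conformally flat space $\Hp^{n-1}\times\R$.

\subsection{Symmetry and symmetry breaking}
Carnot groups have no reflections in hyperplanes in general. The Sobolev extremals of the Heisenberg group were found by Jerison and Lee \cite{JL}; see \cite{GV,FL,Ya} for other approaches and for groups of Heisenberg type. These works use explicit solutions. The next result does not.

\begin{ecor}[Carnot groups]\label{carnot}
Let $\Gamma$ be the square of the horizontal gradient.
\begin{enumerate}
\item[(i)] Let $M$ be a nonabelian Carnot group of topological dimension $d$ and homogeneous dimension $n$, and let $S=0$. Let $K$ be the identity component of its group of isometric graded automorphisms. After a translation, every extremal is invariant under a subgroup of $K$ of codimension at most $n-d-1$. In particular, it is $K$-invariant if $M$ has step two and a one-dimensional second layer.
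\item[(ii)] Let $M=\mathbf C^\ell\times\R$ be the Heisenberg group, $\ell\ge3$, let $S=1$ and $2+\frac1{\ell-1}\le p<2+\frac2\ell$. After a translation, every extremal is a function of $(|z|,t)$.
\end{enumerate}
\end{ecor}

Part (i) covers all anisotropic Heisenberg groups. Part (ii) concerns the ground states of the nonlinear Schr\"odinger equation, and covers every Sobolev-subcritical exponent from the $L^2$-critical one upwards.

Theorem~\ref{main} also restricts the scope of the Felli-Schneider criterion. On a cylinder $\R\times\Sigma$ with $S=\frac{(n-2)^2}4\alpha^2$, the radial solution is $u_\alpha(s)=\cosh(\alpha s)^{-\frac{n-2}2}$. It is linearly stable if and only if $\alpha^2\le\lambda_1/(n-1)$, where $\lambda_1$ is the first nonzero eigenvalue of $\Sigma$. The CKN inequalities correspond to $\Sigma=\Sp^{d-1}$, where $\lambda_1$ has multiplicity $d\le n$.

\begin{ecor}[Symmetry breaking before linear instability]\label{fs}
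Let $\Sigma$ be closed and connected, with $\dim\Sigma+1\le n$. If $\lambda_1$ has multiplicity greater than $n$, then no multiple of $u_\alpha$ is an extremal for $\alpha^2$ in a neighbourhood of $\lambda_1/(n-1)$.
\end{ecor}

\begin{erem}
The bound $n+1$ becomes void as $p\to2$, and Corollary~\ref{carnot}(ii) leaves small exponents open. We do not know whether \eqref{eqproj} holds on the irreducible compact symmetric spaces of higher rank.
\end{erem}

Section~2 contains the proof of Theorem~\ref{mult}, and Section~3 that of Theorem~\ref{main} and its corollaries. Theorems~\ref{proj} and~\ref{hyp} are proved in Sections~4 and~5. The appendix collects formulas on rank one spaces and two standard lemmas.

\section{The Poincar\'e extremals of a tight Sobolev inequality}
Assume \eqref{tight}. The semigroup $P_t=e^{tL}$ is then ultracontractive, with $\|P_1\|_{2\to\infty}$ bounded in terms of $n$ \cite[Sec.~2.4]{Da}. Since $\mu$ is finite, $P_t$ has a bounded kernel $p_t$, the embedding $\mathcal D\subset L^2(\mu)$ is compact, and eigenfunctions are bounded. Set
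$$
q=p-1=\frac{n+2}{n-2},\qquad \Q(f)=\frac1n\E(f)-\int f^2d\mu .
$$
Let $z\in\mathcal D$ have mean zero and $\|z\|_\infty\le\frac12$. We apply \eqref{tight} to $1+z$, expand, and divide by $p-2=\frac4{n-2}$:
\begin{equation}\label{taylor}
0\le\Q(z)-\frac q3\int z^3d\mu-\frac{q(q-2)}{12}\int z^4d\mu+\frac{q^2}4\Big(\int z^2d\mu\Big)^2+O(\|z\|_\infty^5).
\end{equation}
The implied constant depends only on $n$.

We also need the Stroock-Varopoulos inequality: for bounded $\varphi\in\mathcal D$,
\begin{equation}\label{sv}
\E(\varphi^2)\le\tfrac43\,\E(\varphi,\varphi^3).
\end{equation}
Indeed, $\E(f,g)=\lim_{t\to0}\frac1{2t}\iint(f(x)-f(y))(g(x)-g(y))p_t(x,y)\,d\mu\,d\mu$, and $(a^2-b^2)^2\le\frac43(a-b)(a^3-b^3)$ for all real $a,b$.

\begin{eprop}[Fourth moment]\label{kurt}
Every $\varphi\in\ker(L+n)$ satisfies
$$
\int\varphi^4d\mu\le\frac{3(n+1)}{n+3}\Big(\int\varphi^2d\mu\Big)^2 .
$$
In case of equality, $L(\varphi^2)=-2(n+1)\big(\varphi^2-\int\varphi^2d\mu\big)$.
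\end{eprop}

\begin{proof}
Write $m_k=\int\varphi^kd\mu$. Take $z=t\varphi+t^2h$ in \eqref{taylor}, with $h\in\mathcal D$ bounded and of mean zero. Then $\Q(z)=t^4\Q(h)$. The term of order $t^3$ gives $m_3=0$, and the term of order $t^4$ gives
\begin{equation}\label{quartic}
J(h):=\Q(h)-q\int\varphi^2h\,d\mu-\frac{q(q-2)}{12}m_4+\frac{q^2}4m_2^2\ge0 .
\end{equation}
On the round and CKN spheres, extremals have the form $(1+t\varphi)^{-\frac{n-2}2}$. Their expansion suggests the choice
$$
h_\varphi=c\,(\varphi^2-m_2),\qquad c=\frac n{2(n-2)} .
$$
By \eqref{sv}, $\E(\varphi^2)\le\frac43nm_4$, so $\Q(h_\varphi)\le c^2(\frac13m_4+m_2^2)$. Therefore
\begin{equation}\label{value}
J(h_\varphi)\le\Big(\frac{c^2}3-qc-\frac{q(q-2)}{12}\Big)m_4+\Big(c+\frac q2\Big)^2m_2^2
=\frac{n+1}{3(n-2)^2}\big(3(n+1)m_2^2-(n+3)m_4\big).
\end{equation}
This proves the inequality. In case of equality, $J(h_\varphi)=0$, so $h_\varphi$ minimizes $J$. Its Euler-Lagrange equation is $-\frac1nLh_\varphi-h_\varphi=\frac q{2c}h_\varphi$, that is, $Lh_\varphi=-2(n+1)h_\varphi$.
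\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
Let $\psi_1,\dots,\psi_N$ be bounded orthonormal functions, $\Psi=(\psi_1,\dots,\psi_N)$, and let $\xi$ be uniformly distributed on $\Sp^{N-1}$. By Jensen's inequality,
\begin{equation}\label{avg}
\mathbf E\int(\xi\cdot\Psi)^4d\mu=\frac3{N(N+2)}\int|\Psi|^4d\mu\ge\frac{3N}{N+2},
\end{equation}
with equality only if $|\Psi|^2=N$. If the $\psi_i$ lie in $\ker(L+n)$, Proposition~\ref{kurt} gives $\frac N{N+2}\le\frac{n+1}{n+3}$, that is, $N\le n+1$.

If $N=n+1$, then $|\Psi|^2=n+1$ and equality holds in Proposition~\ref{kurt} for every $\xi\cdot\Psi$. By polarization, the functions $\varphi_i=\psi_i/\sqrt{n+1}$ satisfy \eqref{rigid}.

Finally, let $N=\lfloor n\rfloor+2$, and suppose that the $\psi_i$ are eigenfunctions with eigenvalues in $[n,n+\eta]$, $\eta\le1$. There is no eigenvalue in $(0,n)$, by Poincar\'e's inequality. By \eqref{avg}, some $\varphi=\xi\cdot\Psi$ has $m_2=1$ and $m_4\ge\frac{3N}{N+2}>\frac{3(n+1)}{n+3}$. Changing its sign if needed, we have $m_3\ge0$. Moreover $\|L\varphi+n\varphi\|_2\le\eta$, and $\|\varphi\|_\infty$ is bounded in terms of $n$. Hence $\Q(\varphi)$, $\Q(\varphi,h_\varphi)$ and the error in \eqref{value} are $O(\eta)$. With $z=t\varphi+t^2h_\varphi$, \eqref{taylor} gives
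$$
0\le c_1\eta t^2-c_2t^4+c_1t^5,\qquad 0<t\le t_0,
$$
where $c_1,c_2,t_0>0$ depend only on $n$. The choice $t=\min(t_0,c_2/(2c_1))$ bounds $\eta$ from below.
\end{proof}

\section{Conformal invariance and symmetry of the extremals}

\begin{proof}[Proof of Theorem~\ref{main}]
The Euler-Lagrange equation of $u$ is $C\B(u,\cdot)=\int u^{p-1}\cdot\,d\mu$. Test it against $f^2u$, with $f\in\mathcal C_c^\infty(M)$, and use $\Gamma(fu)=u^2\Gamma(f)+\Gamma(u,f^2u)$. This gives
$$
C\B(fu)=\int f^2d\mu_u+\frac4{n(n-2)}\E_u(f).
$$
So $f\mapsto fu$ extends to an isometry from the domain $\mathcal D$ of $\E_u$, normed by the right-hand side, onto $(\mathcal H,C\B)$. Since $u\in\mathcal H$ and $C\B(u)=1$, we have $1\in\mathcal D$ and $\E_u(1)=0$. Inequality \eqref{sob} becomes \eqref{tight} for $(\mu_u,\E_u)$.

(i) Theorem~\ref{mult} gives $N(u)\le n+1$. Assume equality. The functions $\varphi_i$ are smooth by hypoellipticity, and \eqref{rigid} gives
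$$
\Gamma_u(\varphi_i,\varphi_j)=\tfrac12L_u(\varphi_i\varphi_j)+n\varphi_i\varphi_j=\delta_{ij}-\varphi_i\varphi_j .
$$
Thus $\Phi=(\varphi_i):M\to\Sp^n$ sends $\Gamma_u$ to the round carr\'e du champ, and $\Gamma$ has rank at least $n$ everywhere. On the other hand, testing \eqref{sob} on functions $\chi(x/\varepsilon)$ in a chart shows that $\dim M\le n$. Hence $\dim M=n$, $\Gamma$ is Riemannian, and $\Phi$ is a local isometry.

(ii) Let $\Pi$ be the orthogonal projection of $L^2(\mu_u)$ onto $\ker(L_u+n)$. We claim that $fu\mapsto\Pi f$ is injective on the extremals close to $u$. Otherwise there are extremals $f_ju\ne g_ju$ with $f_j,g_j\to1$ in $L^p(\mu_u)$ and $\Pi f_j=\Pi g_j$. Both $f_j$ and $g_j$ solve $f-\frac{p-2}nL_uf=f^{p-1}$. So $h_j=(f_j-g_j)/\|f_j-g_j\|_{\mathcal D}$ solves, weakly,
$$
h_j-\frac{p-2}nL_uh_j=W_jh_j,\qquad W_j=(p-1)\int_0^1\big(tf_j+(1-t)g_j\big)^{p-2}dt,
$$
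and $W_j\to p-1$ in $L^{n/2}(\mu_u)$. A subsequence of $(h_j)$ converges to some $h$, weakly in $\mathcal D$ and strongly in $L^2(\mu_u)$. Since $1=\int W_jh_j^2d\mu_u\to(p-1)\int h^2d\mu_u$, we have $h\neq0$. But $L_uh=-nh$ and $\Pi h=0$, a contradiction.

(iii) The orbit map $G/G_u\to L^p(\mu)$ is continuous and injective. The claim follows from (ii) and invariance of domain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{yam}]
Apply Theorem~\ref{main} with $S=\frac{n-2}{4(n-1)}sc_g$, $u$ constant, and $G$ the conformal group. A local isometry from a closed connected manifold to $\Sp^n$ is a covering map, hence an isometry. So $N(u)\le n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{carnot}]
In both cases $\Gamma$ is not Riemannian, so $N(u)<n+1$. In (i), let $G=M\rtimes(\R_+^*\times K)$, where $\R_+^*$ acts by the dilations normalized in $L^p$. In (ii), let $G=M\rtimes K$, with $K=U(\ell)$. If $g$ tends to infinity in $G$, then $g\cdot u$ tends weakly to $0$ in $L^p$. Hence $G_u$ is compact, and it is conjugate to a subgroup of the maximal compact subgroup $K$. Since dilations commute with $K$, we may assume after a translation that $G_u\subset K$. Let $k$ be its codimension in $K$.

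In (i), Theorem~\ref{main} gives $d+1+k\le n$, which is the claim.

In (ii), $n=\frac{2p}{p-2}\le4\ell-2$ and $2\ell+1+k<n+1$, so $k<2\ell-2$. A closed subgroup of $SU(\ell)$ of codimension less than $2\ell-2$ is $SU(\ell)$ itself or, when $\ell=4$, has identity component conjugate to $Sp(2)$; see \cite{Ma}. In either case $G_u\cap SU(\ell)$ is transitive on the unit sphere of $\mathbf C^\ell$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fs}]
Let $\alpha^2=\lambda_1/(n-1)$, and suppose that a multiple $u$ of $u_\alpha$ is an extremal. Then
$$
L_u=\alpha^{-2}\cosh^2(\alpha s)\big[\partial_{ss}-(n-2)\alpha\tanh(\alpha s)\partial_s+\Delta_\Sigma\big].
$$
The kernel of $L_u+n$ contains $\tanh(\alpha s)$ and $\phi/\cosh(\alpha s)$ for every $\phi\in\ker(\Delta_\Sigma+\lambda_1)$. So $N(u)>n+1$, which is impossible. Therefore some test function has a strictly smaller quotient $\B/\|\cdot\|_p^2$ than $u_\alpha$. This strict inequality persists for nearby values of $\alpha$.
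\end{proof}

\section{Sobolev's inequality for the projective spaces}
Let $X$ be as in Theorem~\ref{proj}, with the notation of Section~\ref{app1}. We consider \eqref{sob} on $X$ with $S=\Lambda$, a positive constant, and we set $\lambda=(p-2)\Lambda$. The first step is where Theorem~\ref{main} enters.

\begin{eprop}[Radial symmetry]\label{radial}
Every extremal is a function of the distance to some point $o\in X$.
\end{eprop}

\begin{proof}
Let $u$ be a nonconstant extremal, $G$ the isometry group, and $H=G_u$. Since $X$ is closed and is not a sphere, Theorem~\ref{main} gives $\dim H\ge\dim G-n$. Take $x$ with $\nabla u(x)\ne0$, and let $\nu=\nabla u/|\nabla u|$ near $x$. The orbit $H\cdot x$ lies in a level set of $u$, and $H_x$ lies in the stabilizer $G_\nu$ of the vector $\nu(x)$. Hence
$$
\dim H=\dim H\cdot x+\dim H_x\le(n-1)+\big(\dim G-(2n-1)\big)=\dim G-n .
$$
So equality holds. It follows that $T_x(H\cdot x)=\nu^\perp$, and that $H$ contains the identity component $G^0_\nu$.

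The shape operator $e\mapsto\nabla_e\nu$ on $\nu^\perp=E_1(\nu)\oplus E_4(\nu)$ is symmetric and commutes with $G_\nu^0$. Since $E_1(\nu)$ is irreducible and has larger dimension than $E_4(\nu)$, this operator acts on $E_1(\nu)$ as a scalar $\kappa$.

Let $\gamma(r)=\exp_x(r\nu)$. Given $e\in E_1(\nu)$, choose a Killing field $Z$ in the Lie algebra of $H$ with $Z(x)=e$. As $[Z,\nu]=0$, we have $\nabla_\nu Z=\kappa e$ at $x$. Since $Z$ is a Jacobi field along $\gamma$,
$$
Z(\gamma(r))=(\cos r+\kappa\sin r)\,e(r),
$$
where $e(r)$ is the parallel transport of $e$. Choose $r_0$ with $\cos r_0+\kappa\sin r_0=0$, and let $o=\gamma(r_0)$, $\omega=\gamma'(r_0)$. Then $Z(o)=0$, and $\nabla_\omega Z$ is a nonzero multiple of $e(r_0)$.

So the orbit of $\omega$ under $H_o$, in the unit sphere of $T_oX$, has a tangent space which contains $E_1(\omega)$. By invariance, the same is true at each of its points. The distribution $E_1$ is bracket generating, so this compact orbit is open, and it is the whole sphere.
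\end{proof}

\begin{eprop}[Rigidity]\label{rigidity}
If $\lambda\le\lambda_1=2(n+a)$, every extremal is constant.
\end{eprop}

\begin{proof}
Let $u$ be a nonconstant extremal. By Proposition~\ref{radial}, a multiple of $u$ can be written $v^{-\frac{n-2}2}$, where $v=v(r)$, $r\in[0,\frac\pi2]$, and
\begin{equation}\label{pressure}
v\Delta v-\frac n2|\nabla v|^2+\frac\lambda2v^2=\frac n2 .
\end{equation}
The measure $\mu_u$ is proportional to $v^{-n}dV$, and $L_uf=v^n\,\mathrm{div}(v^{2-n}\nabla f)$.

\emph{Step 1: $v$ is monotone.} Let $Z$ be a Killing field with $Z(o)\ne0$. Differentiating \eqref{pressure} along $Z$ shows that $Zv/v\in\ker(L_u+n)$. By Poincar\'e's inequality, $n$ is the first nonzero eigenvalue of $-L_u$. So $Zv$ has two nodal domains, by Courant's theorem. Now $Zv(\exp_o r\omega)=v'(r)\langle Z(o),\omega\rangle$. By uniqueness for \eqref{pressure}, $v'$ vanishes on no interval. A zero of $v'$ in $(0,\frac\pi2)$ would then produce at least three nodal domains. Hence there is none.

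\emph{Step 2: $v$ is increasing.} The function $v$ is smooth in the variable $s=\sin^2r\in[0,1]$, in which
$$
\Delta=\sigma\partial_{ss}+(2n-\lambda_1s)\partial_s,\qquad \sigma=4s(1-s).
$$
Let $w=\partial_sv$ and $\varrho=s^{n/2}(1-s)^{a/2}v^{1-n}$. Differentiating \eqref{pressure} in $s$ gives
$$
\partial_s(\sigma\varrho\,\partial_sw)=\varrho\Big((\lambda_1-\lambda)w-2(n-a)\frac{sw^2}v\Big).
$$
Integrating over $[0,1]$, we find $(\lambda_1-\lambda)\int_0^1\varrho w\,ds>0$. Since $\lambda\le\lambda_1$, Step 1 shows that $v'>0$ on $(0,\frac\pi2)$.

\emph{Step 3: a Pohozaev identity.} As in Obata's argument, consider $P=\Delta v+\lambda v$ and the radial component $h=v''-\frac1n\Delta v$ of the traceless Hessian. Differentiating \eqref{pressure} in $r$ gives
\begin{equation}\label{P}
P'=nh\,\frac{v'}v .
\end{equation}
Let $A=\sin^{n-1}r\cos^{a-1}r$ and $m=A'/A$. Then $h=\frac{n-1}n\Delta v-mv'$ and $(n-1)v''=nh+mv'$. Together with \eqref{P}, this shows that $F=A^{\frac n{n-1}}v^{1-n}h$ satisfies
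$$
F'=A^{\frac n{n-1}}v^{1-n}v'\Big(\mathcal R-\frac{n-1}n\lambda\Big),\qquad
\mathcal R=-m'-\frac{m^2}{n-1}=n+3a-4+\frac{(a-1)(n-a)}{n-1}\tan^2r .
$$
If $a\ge2$, then $\mathcal R$ is strictly increasing and $F(0)=F(\frac\pi2)=0$. So $F<0$ on $(0,\frac\pi2)$. If $a=1$, then $F$ is monotone, $F(0)=0$, and $F(\frac\pi2)$ has the sign of $v''(\frac\pi2)$. This number is nonpositive by Step 2, and nonzero because $v$ is not constant and the equation is regular at $\frac\pi2$. Again $F<0$ on $(0,\frac\pi2)$. By \eqref{P}, $P$ is strictly decreasing.

\emph{Step 4: instability.} By \eqref{pressure}, the function $z=1/v$ satisfies $L_uz+nz=P$. Hence
$$
\E_u(z)-n\,\mathrm{Var}_{\mu_u}(z)=-\mathrm{Cov}_{\mu_u}(P,z)<0,
$$
because $P$ and $z$ are both strictly decreasing in $r$. This contradicts Poincar\'e's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proj}]
Let $\Lambda_*=C_n^{-1}V^{-2/n}$, $\Lambda_1=\lambda_1/(p-2)$ and $\Lambda=\min(\Lambda_*,\Lambda_1)$. If constants do not achieve equality in \eqref{sob}, then $C>\Lambda^{-1}V^{-2/n}\ge C_n$. Lemma~\ref{exist} then provides a nonconstant extremal, against Proposition~\ref{rigidity}. So constants achieve equality.

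If $\Lambda=\Lambda_1$, the nullity of the constant extremal is the multiplicity of $\lambda_1$, which exceeds $n+1$. This contradicts Theorem~\ref{main}. Therefore $\Lambda=\Lambda_*<\Lambda_1$ and $C=C_n$, which is \eqref{eqproj}. The cases of equality are given by Proposition~\ref{rigidity}.
\end{proof}

\section{Sobolev's inequality for the symmetric spaces of nonpositive curvature}
The Euclidean and real hyperbolic cases of Theorem~\ref{hyp} were recalled in the introduction. We prove \eqref{eqhyp} for all the other spaces.

\subsection{Rank one}
Let $X$ be a complex, quaternionic or octonionic hyperbolic space, so that $a\in\{2,4,8\}$ and $n\ge2a$. Set
$$
A=\sinh^{n-1}r\cosh^{a-1}r,\qquad \tau=\int_0^rA,\qquad R=(n\tau)^{1/n}.
$$
Thus $R$ is the radius of the Euclidean ball with the same volume as the ball of radius $r$ in $X$.

\begin{elem}[Comparison of balls]\label{profile}
$A^2\ge R^{2n-2}+4\lambda_0\tau^2$.
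\end{elem}

\begin{proof}
As functions of $\tau$, both sides vanish at $0$ together with their first derivatives. Moreover
$$
\frac12\frac{d^2A^2}{d\tau^2}=\frac{A''(r)}{A}=4\lambda_0+\frac{(n-1)(n-2)}{\sinh^2r}-\frac{(a-1)(a-2)}{\cosh^2r},
\qquad \frac12\frac{d^2R^{2n-2}}{d\tau^2}=\frac{(n-1)(n-2)}{R^2}.
$$
With $x=\sinh r$, it is therefore enough to show that
\begin{equation}\label{goal}
\frac{x^2}{R^2}\le1-\frac{(a-1)(a-2)}{(n-1)(n-2)}\tanh^2r .
\end{equation}
We have $R^n=n\int_0^xy^{n-1}(1+y^2)^{\frac{a-2}2}dy$. If $a=2$, then $R=x$. If $a\ge4$, Jensen's inequality and then concavity give
$$
\frac{x^2}{R^2}\le\Big(1+\frac n{n+2}x^2\Big)^{-\frac{a-2}n}\le\Big(1-\frac n{n+2}\tanh^2r\Big)^{\frac{a-2}n}\le1-\frac{a-2}{n+2}\tanh^2r .
$$
This implies \eqref{goal}, because $(a-1)(n+2)\le\frac{n-2}2(n+2)\le(n-1)(n-2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp} in rank one]
Let first $u$ be radial. We use the volume variable and Hardy's inequality, as in \cite{Ng}. By Lemma~\ref{profile},
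$$
\|\nabla u\|_2^2=|\Sp^{n-1}|\int_0^\infty A^2(\partial_\tau u)^2d\tau
\ge|\Sp^{n-1}|\int_0^\infty\big(R^{2n-2}+4\lambda_0\tau^2\big)(\partial_\tau u)^2d\tau\ge C_n^{-1}\|u\|_p^2+\lambda_0\|u\|_2^2 .
$$
The last step uses Sobolev's inequality on $\R^n$ and $4\int\tau^2(\partial_\tau u)^2d\tau\ge\int u^2d\tau$.

Suppose now that \eqref{eqhyp} fails. Then for some constant $S=\Lambda>-\lambda_0$, the optimal constant in \eqref{sob} satisfies $C>C_n$. By Lemma~\ref{exist}, there is an extremal $u$. Let $G$ be the identity component of the isometry group. Since $u\in L^p$, the group $G_u$ is compact, so it fixes a point $o$ by Cartan's theorem. The space $X$ is not locally conformally flat, hence $\dim G-\dim G_u\le n$ by Theorem~\ref{main}. So $G_u$ is the whole (connected) stabilizer of $o$, and $u$ is radial. The inequality above gives $C\le C_n$, a contradiction.
\end{proof}

\subsection{Higher rank}
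\begin{proof}[Proof of Theorem~\ref{hyp} in rank $k\ge2$]
By the Iwasawa decomposition, $X=\R^k\times\mathcal N$ with a metric $|db|^2+g_b$. Here $\mathcal N$ is a simply connected nilpotent group and each $g_b$ is left-invariant. One can choose orthonormal coordinates $b=(t,\theta,b')\in\R\times\R\times\R^{k-2}$ such that the volume of $g_b$ is $e^{-2\sqrt{\lambda_0}\,t}$ times a fixed Haar measure, see \cite{Hel}. As $X$ is not flat, we may rescale so that $2\sqrt{\lambda_0}=n-2$.

On a simply connected nilpotent group of dimension $j$, nonempty compact sets satisfy the Brunn-Minkowski inequality $|EE'|^{1/j}\ge|E|^{1/j}+|E'|^{1/j}$, see \cite{Po}. Taking for $E'$ a small ball, we see that every left-invariant Riemannian metric satisfies the Euclidean isoperimetric inequality.

We apply Lemma~\ref{fibre} twice. The first application replaces $\mathcal N$ by $\R^{n-k}$. The second is made along the flat fibres $\R^{k-2}\times\R^{n-k}$ over the $(t,\theta)$-plane. It remains to prove \eqref{eqhyp}, with $\lambda_0=\frac{(n-2)^2}4$, for compactly supported Lipschitz functions and the metric
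$$
dt^2+d\theta^2+e^{-2t}|dx|^2=y^{-2}\big(dy^2+y^2d\theta^2+|dx|^2\big),\qquad y=e^t,\quad x\in\R^{n-2}.
$$
This is $\Hp^{n-1}\times\R$, whose conformal Laplacian is exactly $-\Delta-\lambda_0$. By conformal invariance, \eqref{eqhyp} becomes $\|f\|_p^2\le C_n\|\nabla f\|_2^2$ on $\Omega\times\R^{n-2}$, where $\Omega$ is the universal cover of the punctured plane. A simply connected flat surface satisfies the planar isoperimetric inequality (Carleman's inequality, see \cite{Os}). A third application of Lemma~\ref{fibre} replaces $\Omega$ by $\R^2$, and Sobolev's inequality on $\R^n$ concludes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Formulas on the rank one symmetric spaces}\label{app1}
The following facts are classical, see \cite{Be,Hel}. Let $a=\dim_\R\mathbf K\in\{1,2,4,8\}$, $\ell\ge2$ and $n=a\ell\ge3$, with $\ell=2$ if $a=8$. We normalize $\mathbf KP^\ell$ to have diameter $\frac\pi2$.
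\begin{itemize}
\item The volume density in polar coordinates is $\sin^{n-1}r\cos^{a-1}r$.
\item The first nonzero eigenvalue is $\lambda_1=2(n+a)$. Its multiplicity is $\ell+a\frac{\ell(\ell+1)}2>n+1$.
\item The isometry group is transitive on the unit tangent bundle. For a unit vector $\nu$, the operator $R(\cdot,\nu)\nu$ on $\nu^\perp$ has eigenvalues $1$ and $4$, with eigenspaces $E_1(\nu)$ and $E_4(\nu)$ of dimensions $n-a$ and $a-1$. These are parallel along the geodesic tangent to $\nu$.
\item The identity component of the stabilizer of $\nu$ acts irreducibly on $E_1(\nu)$.
\item On the unit sphere of a tangent space, $E_1$ is the horizontal distribution of the Hopf fibration, or the whole tangent bundle if $a=1$. It is bracket generating.
\item The dual hyperbolic space has density $\sinh^{n-1}r\cosh^{a-1}r$, and $4\lambda_0=(n+a-2)^2$.
\end{itemize}

\subsection{Existence of extremals and symmetrization along fibres}

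\begin{elem}\label{exist}
Let $X$ be a homogeneous Riemannian manifold of dimension $n\ge3$, and let $S=\Lambda>-\lambda_0$ be constant. If the optimal constant in \eqref{sob} satisfies $C>C_n$, then there is an extremal.
\end{elem}

\begin{proof}
The form $\B$ defines a norm equivalent to that of $H^1(X)$. Take $u_j\ge0$ with $\|u_j\|_p=1$ and $C\B(u_j)\to1$, and fix $s\in(2,p)$.

Suppose that $u_j\to0$ in $L^s$. Then $w_j=(u_j-1)_+$ tends to $0$ in $L^1\cap L^2$, and $\|w_j\|_p\to1$. Also
$$
\B(u_j)=\B(w_j)+\B(u_j-w_j)+2\Lambda\int w_j\ge\|\nabla w_j\|_2^2+o(1).
$$
For each $\varepsilon>0$, Aubin's inequality $\|w\|_p^2\le(C_n+\varepsilon)\|\nabla w\|_2^2+B_\varepsilon\|w\|_2^2$ holds on $X$, see \cite{He}. It gives $C\le C_n$, a contradiction.

So, by Lions' vanishing lemma \cite{Li}, after applying isometries and extracting a subsequence, $u_j\to u\ne0$ weakly in $H^1$ and almost everywhere. Let $\beta=\|u\|_p^p\in(0,1]$. By the Brezis-Lieb lemma,
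$$
1=C\B(u)+\lim C\B(u_j-u)\ge\beta^{2/p}+(1-\beta)^{2/p}.
$$
Hence $\beta=1$, and $u$ is an extremal.
\end{proof}

The next lemma is the usual fibrewise symmetrization; compare \cite[Lemma~2.1]{ADH}.

\begin{elem}\label{fibre}
Let $F$ be a $j$-dimensional manifold with a measure $df$. Let $(g_b)_{b\in\R^i}$ be a smooth family of metrics on $F$ with volume $\phi(b)^jdf$, each satisfying the Euclidean isoperimetric inequality. For every compactly supported Lipschitz function $u\ge0$ on $(\R^i\times F,|db|^2+g_b)$, there is such a function $u^*$ on $(\R^i\times\R^j,|db|^2+\phi(b)^2|dx|^2)$ with the same $L^2$ and $L^p$ norms, and $\|\nabla u^*\|_2\le\|\nabla u\|_2$.
\end{elem}

\begin{proof}
Let $u^*(b,\cdot)$ be the radial nonincreasing function on $(\R^j,dx)$ which is equimeasurable with $u(b,\cdot)$ on $(F,df)$. The norms are preserved. The P\'olya-Szeg\H{o} inequality in each fibre bounds the gradient in $x$, in $L^2$ and in $L^\infty$. Rearrangement is a contraction from $L^2(df)$ to $L^2(dx)$, and likewise in $L^\infty$. Applied to $u(b+\varepsilon e,\cdot)$ and $u(b,\cdot)$ with $\varepsilon\to0$, this bounds each derivative in $b$.
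\end{proof}

\end{document}
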